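\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in, footskip=1cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\le{\leqslant} \def\ge{\geqslant}

\begin{document}
\title[Sums of powers in function fields]{Sums of powers in function fields: the maximal order in the unrestricted Waring problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11T55}
\keywords{Waring's problem, function fields, polynomial identities}

\begin{abstract}
Let $q$ be a power of a prime $p$, and let $v_q(k)$ be the least $s$ such that every sum of $k$-th powers in $\mathbb F_q[t]$ is a sum of $s$ such powers, of unrestricted degree. We prove that $v_q(k)=O_p(\log k)$. This replaces the general bound of order $k\log k$ due to Liu and Wooley, and it determines the maximal order of $v_q(k)$ for every fixed $q$. We also show that when $p\nmid k$, every polynomial over an infinite field of characteristic $p$ is a sum of $O_p(\nu)$ $k$-th powers, where $\nu$ is the number of non-zero digits of $k$ in base $p$.
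\end{abstract}

\maketitle

\section{Introduction}
The study of Waring's problem for polynomials over a finite field began with Paley \cite{Pal1933} in 1933. The problem has two forms. In the strict form, the degrees of the summands must be essentially as small as the degree of the polynomial represented permits. For exponents $k$ prime to the characteristic, a counting argument then shows that at least $k$ summands are needed. In the unrestricted form, which is the one considered by Paley, the summands may have any degree, and no such argument applies. In this paper we show that the number of summands required in the unrestricted problem grows only logarithmically with the exponent.

We first fix some notation. Throughout, the letter $p$ denotes a prime, $q$ is a power of $p$, and $\mathbb F_q$ is the field of $q$ elements. Rings have an identity element, and are commutative unless we indicate otherwise.

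\begin{definition}\label{def1.1}
Given a ring $R$ and a positive integer $k$, we write $v(R,k)$ for the least integer $s\ge 0$ such that every sum of $k$-th powers in $R$ is a sum of at most $s$ $k$-th powers. If there is no such integer, we put $v(R,k)=\infty$. We abbreviate $v(\mathbb F_q[t],k)$ to $v_q(k)$.
\end{definition}

Paley's estimates were improved and extended to algebras over fields by Vaserstein \cite{Vas1987,Vas1992}. Liu and Wooley \cite{LW2007} subsequently proved that $v_q(k)\le k+1$ when $q\ge k^{2k+2}$, and that for every $q$ one has
\[
v_q(k)\le \bigl(\tfrac43+o(1)\bigr)k\log k,
\]
with refinements that depend on the characteristic. The strict problem has been treated by the circle method in \cite{LW2010} and, more recently, in \cite{Has2026}, but the counting obstruction prevents results of that kind from supplying fewer than $k$ summands. So far as we are aware, no bound $v_q(k)=o(k)$ valid for all exponents has been recorded for any fixed $q$. Our main result identifies the true rate of growth.

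\begin{theorem}\label{thm1.2}
For every integer $k\ge 2$, one has
\begin{equation}\label{1.1}
v_q(k)\le p^{300}\log k.
\end{equation}
Moreover, whenever $X\ge 2$, one has
\begin{equation}\label{1.2}
\frac{\log X}{6\log q}\le \max_{1\le k\le X}v_q(k)\le p^{300}\log X.
\end{equation}
\end{theorem}

We have not tried to optimise the exponent $300$. Some power of $p$ must appear in \eqref{1.1}, since reduction modulo $t$ shows that $v_p(p-1)\ge p-1$. The new content of the theorem is the upper bound. The lower bound in \eqref{1.2} comes from known examples in Waring's problem for finite fields, which we recall in \S5.

The situation is quite different in characteristic zero, where Newman and Slater \cite{NS1979} showed that $v(\mathbb C[t],k)\gg \sqrt k$. Over an algebraically closed field $\mathbb F$ of characteristic $p$, on the other hand, it was known that the digits of $k$ may be exploited. Let $k_1,\ldots,k_\nu$ be the non-zero digits of $k$ in base $p$, write $\nu=\nu(k)$ for their number, and suppose that $p\nmid k$. Vaserstein \cite[Theorem 2]{Vas1992} proved that
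\[
v(\mathbb F[t],k)\le (k_1+1)\cdots(k_\nu+1)-1,
\]
a bound that is exponential in $\nu$. Dutter and Love \cite{DL2016} obtained the bound $4(k_1+\ldots+k_\nu)$ when $p$ is odd and has odd order modulo $k$, together with weaker estimates in other cases. In particular, they bounded $v(\mathbb F[t],p^r-1)$ by a power of $r$ whose exponent depends on $p$. Their work is the closest to ours. However, their identities use roots of unity whose order grows with the digit sum of $k$, and so are not available over a fixed finite field. We obtain a bound linear in $\nu(k)$ for every $p$ and every $k$ prime to $p$, and we need no roots of unity.

\begin{theorem}\label{thm1.3}
Let $\mathbb F$ be an infinite field of characteristic $p$, and suppose that $p\nmid k$. Then the variable $y$ is a sum of at most $p^{300}\nu(k)$ $k$-th powers in $\mathbb F[y]$. The same number of $k$-th powers therefore suffices to represent each element of any associative $\mathbb F$-algebra, commutative or not.
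\end{theorem}

We do not prove a matching lower bound in this setting. The bound \eqref{1.1} also extends to a wide class of rings, including the polynomial rings $\mathbb F_q[t_1,\ldots,t_d]$ and the rings of $S$-integers of global function fields.

\begin{theorem}\label{thm1.4}
Let $R$ be a Noetherian $\mathbb F_p$-algebra of finite Krull dimension $d$. Then for every $k\ge 2$, one has $v(R,k)\le (d+1)p^{300}\log k$.
\end{theorem}

Our argument is elementary. Call a polynomial short if it is a sum of $O_p(1)$ $k$-th powers. We choose a power $Q$ of $p$ with $Q\equiv 1\pmod k$, so that every $(Q-1)$-th power is a $k$-th power. The additivity of $x\mapsto x^Q$ then supplies relations between $k$-th powers in which the number of terms does not depend on $k$. From these we deduce that, up to a fixed factor, any product $ab$ is a linear combination of $a^p$, $b^p$ and $1$ with short coefficients. Since taking a $p$-th power does not lengthen a sum of $k$-th powers, the cost of a multiplication becomes comparable to that of an addition. A halving argument now shows that a product of $n$ short polynomials, multiplied by a harmless factor, is a sum of only $O_p(n)$ $k$-th powers. The theorems follow from an identity containing one such product, with $n=\nu(k)$.

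Two of these steps have analogues elsewhere. Lemmata \ref{lem2.2} and \ref{lem2.3} below imitate familiar properties of the real holomorphy ring, which Becker \cite{Bec1982} applied to sums of even powers in real fields, and of Pr\"ufer extensions in general (see \cite{KZ1996}). The recursion in \S3 has the same shape as that used by Valiant \cite{Val1976} to build superconcentrators of linear size. We require no results from these sources.

In \S2 we construct the relations between $k$-th powers just described, and in \S3 we treat long products. The upper bounds in all three theorems are established in \S4. Finally, in \S5, we present the example that gives the lower bound in \eqref{1.2}.

\section{Preliminaries}
In any $\mathbb F_p$-algebra $R$, one has $\sum_i x_i^{pk}=\bigl(\sum_i x_i^k\bigr)^p$, and hence
\begin{equation}\label{2.1}
v(R,pk)\le v(R,k).
\end{equation}
Also, one has $\nu(pk)=\nu(k)$ and $v(R,1)\le 1$. It therefore suffices to prove our upper bounds when $k\ge 2$ and $p\nmid k$, and we make these assumptions until the end of \S4. We fix a power $Q>1$ of $p$ with $Q\equiv 1\pmod k$.

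In this section and the next we work in the ring $\mathcal R=\mathbb F_p[t,y]$. The {\it length} $L(a)$ of an element $a\in\mathcal R$ is the least $s\ge 0$ for which one can write
\[
a=c_1x_1^k+\ldots+c_sx_s^k\qquad (c_i\in\mathbb F_p,\ x_i\in\mathcal R).
\]
We put $L(a)=\infty$ if no such expression exists. An element of length $s$ is thus a sum of at most $(p-1)s$ $k$-th powers. Note also that $L(a^{Q-1})\le 1$ for every $a\in\mathcal R$.

\begin{lemma}\label{lem2.1}
Suppose that $a,b\in\mathcal R$ have finite length, and that $j\ge 0$. Then
\begin{gather*}
L(a\pm b)\le L(a)+L(b),\qquad L(ab)\le L(a)L(b),\\
L(a^p)\le L(a),\qquad L(a^j)\le (j+1)^{L(a)}.
\end{gather*}
\end{lemma}

\begin{proof}
The first two bounds follow by adding and multiplying representations. If $a=\sum_{i=1}^s c_ix_i^k$, then $a^p=\sum_{i=1}^s c_i(x_i^p)^k$, which gives the third. Finally, the multinomial expansion of $a^j$ has at most $(j+1)^s$ terms, each an $\mathbb F_p$-multiple of a $k$-th power.
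\end{proof}

We shall use these rules without further comment. Define
\[
D(x)=(x+1)^{Q-1}-x^{Q-1}.
\]
Since $(x+1)^Q=x^Q+1$, we have the identities
\begin{equation}\label{2.2}
(x+1)D(x)=1-x^{Q-1}\quad\text{and}\quad xD(x)=1-(x+1)^{Q-1}.
\end{equation}
It follows that for every $a\in\mathcal R$, each of $D(a)$, $aD(a)$ and $(a+1)D(a)$ has length at most $2$. We now put
\begin{equation}\label{2.3}
\delta=t(t+1)D(t)^3.
\end{equation}
Then $L(\delta)\le 8$. Moreover, we see from \eqref{2.2} that $t(t+1)D(t)=t-t^Q$, so that $\delta$ divides $(t^Q-t)^3$ in $\mathbb F_p[t]$.

\begin{lemma}\label{lem2.2}
For each $a\in\mathcal R$, there exist $E_a,F_a\in\mathcal R$ such that
\begin{equation}\label{2.4}
\delta=E_a+aF_a,
\end{equation}
and such that each of $E_a$, $aE_a$, $F_a$ and $aF_a$ has length at most $16$.
\end{lemma}

\begin{proof}
We have $1-t^{Q-1}=\bigl(1-(ta)^{Q-1}\bigr)-t^{Q-1}(1-a^{Q-1})$. By \eqref{2.2}, this may be rewritten as
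\begin{equation}\label{2.5}
(t+1)D(t)=(ta+1)D(ta)-t^{Q-1}(a+1)D(a).
\end{equation}
Write $U=D(t)$ and $V=tD(t)$, and define
\begin{align*}
E_a&=UVD(ta)-t^{Q-1}UVD(a),\\
F_a&=V^2D(ta)-t^{Q-1}UVD(a).
\end{align*}
On multiplying \eqref{2.5} by $UV$ and using the relation $V=tU$, we obtain \eqref{2.4}. The same relation shows that
\begin{align*}
aE_a&=U^2\cdot taD(ta)-t^{Q-1}UV\cdot aD(a),\\
aF_a&=UV\cdot taD(ta)-t^{Q-1}UV\cdot aD(a).
\end{align*}
Here $L(t^{Q-1})\le 1$, while $U$, $V$, $D(a)$, $aD(a)$, $D(ta)$ and $taD(ta)$ all have length at most $2$. Each of the four displayed expressions is therefore a difference of two elements of length at most $8$.
\end{proof}

The reader may compare \eqref{2.4} with the identity
\[
1=\frac{1}{1+a^2}+a\cdot\frac{a}{1+a^2}
\]
for a real variable $a$, in which the four corresponding quantities are bounded. Our next lemma plays the role of the inequality $|ab|\le 1+|a|^p+|b|^p$. For the remainder of the paper, we write
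\[
\Delta=\delta^{p+2}\quad\text{and}\quad c=p^{38}.
\]

\begin{lemma}\label{lem2.3}
For all $a,b\in\mathcal R$, there exist $\phi,\psi,\chi\in\mathcal R$, each of length at most $c$, such that
\[
\Delta ab=\phi a^p+\psi b^p+\chi.
\]
\end{lemma}

\begin{proof}
Put $g=aF_b$. Two applications of \eqref{2.4} give
\[
\delta ab=(bE_b)a+gb^2\quad\text{and}\quad \delta g=gE_g+g^2F_g.
\]
Since $g^2b^2=(bF_b)^2a^2$, we deduce that
\begin{equation}\label{2.6}
\delta^2ab=\delta(bE_b)\cdot a+(gE_g)\cdot b^2+F_g(bF_b)^2\cdot a^2.
\end{equation}
By Lemma \ref{lem2.2}, the coefficients of $a$, $b^2$ and $a^2$ here have length at most $16^3\le p^{12}$.

Next, let $x\in\mathcal R$ and $j\in\{1,2\}$. On raising \eqref{2.4} to the $p$-th power, with $x$ in place of $a$, and multiplying by $x^j$, we find that
\begin{equation}\label{2.7}
\delta^px^j=(xE_x)^jE_x^{p-j}+(xF_x)^jF_x^{p-j}\cdot x^p.
\end{equation}
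Both $(xE_x)^jE_x^{p-j}$ and $(xF_x)^jF_x^{p-j}$ have length at most $16^2p^{16}\le p^{24}$. We multiply \eqref{2.6} by $\delta^p$, and then apply \eqref{2.7} to each of $a$, $b^2$ and $a^2$. This gives a relation of the required shape, with coefficients of length at most $3p^{36}\le c$.
\end{proof}

It is important that Lemma \ref{lem2.3} makes no assumption on the lengths of $a$ and $b$. We close this section with an estimate for powers of $\Delta$. When $0\le u<p$, one has $(p+2)u+1\le p^3$. Hence, for every $j\ge 0$,
\begin{equation}\label{2.8}
L\bigl(\Delta^{up^j}\bigr)\le L\bigl(\delta^{(p+2)u}\bigr)\le p^{24}\le c\qquad (0\le u<p).
\end{equation}

\section{Long products}
If one expands a product of $n$ elements of length at most $c$, one obtains the bound $c^n$ for its length. The purpose of this section is to prove that, after multiplication by a power of $\Delta$, a linear bound holds.

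\begin{theorem}\label{thm3.1}
Let $n\ge 1$, and suppose that $a_1,\ldots,a_n\in\mathcal R$ each have length at most $c$. Then there is a power $P$ of $p$ for which
\[
L(\Delta^Pa_1\cdots a_n)\le 158c^7n.
\]
\end{theorem}

The induction runs more smoothly for products of matrices. When $M$ is a matrix or vector over $\mathcal R$, we write $L(M)$ for the largest length of an entry of $M$, and $M^{[j]}$ for the result of raising every entry to the power $p^j$. Thus
\[
(MM')^{[j]}=M^{[j]}(M')^{[j]}\quad\text{and}\quad L(M^{[j]})\le L(M).
\]
We denote by $\langle M\rangle$ the entry in the first row and last column of a square matrix $M$.

The next lemma replaces the factors in a matrix product by factors of length at most $c$. The price is one additional row and column, and an error whose length is linear in the number of factors.

\begin{lemma}\label{lem3.2}
Let $m$, $w$ and $\lambda$ be positive integers, and let $A_1,\ldots,A_m$ be $w\times w$ matrices over $\mathcal R$ with $L(A_i)\le\lambda$. Then there exist $(w+1)\times(w+1)$ matrices $B_1,\ldots,B_m$ over $\mathcal R$, with $L(B_i)\le c$, such that
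\[
L\bigl(\Delta^{m+1}\langle A_1\cdots A_m\rangle-\langle B_1\cdots B_m\rangle\bigr)\le 3c^2w^2\lambda m.
\]
\end{lemma}

\begin{proof}
For $1\le i\le m$, let $\mathbf b_i$ be the last column of $A_i\cdots A_m$, and put $\mathbf z_i=\mathbf b_i^{[i-1]}$. The first entry of $\mathbf z_1$ is $\langle A_1\cdots A_m\rangle$.

Suppose that $1\le i<m$. Then $\mathbf z_i=A_i^{[i-1]}\mathbf b_{i+1}^{[i-1]}$. Each entry of $\mathbf z_i$ is therefore a sum of $w$ products $ab$, in which $L(a)\le\lambda$ and $b^p$ runs over the entries of $\mathbf z_{i+1}$. We apply Lemma \ref{lem2.3} to each product. On collecting the coefficients $\psi$ into a $w\times w$ matrix $\Psi_i$, and the terms $\phi a^p+\chi$ into a column vector $\mathbf g_i$, we obtain
\begin{equation}\label{3.1}
\Delta\mathbf z_i=\Psi_i\mathbf z_{i+1}+\mathbf g_i,
\end{equation}
where
\begin{equation}\label{3.2}
L(\Psi_i)\le c\quad\text{and}\quad L(\mathbf g_i)\le w(c\lambda+c)\le 2cw\lambda.
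\end{equation}
We also put $\Psi_m=0$ and $\mathbf g_m=\Delta\mathbf z_m$. Since $L(\mathbf z_m)\le\lambda$, it follows from \eqref{2.8} that \eqref{3.2} holds for $i=m$ as well. By iterating \eqref{3.1}, we reach the formula
\[
\Delta^m\mathbf z_1=\sum_{i=1}^m\Delta^{m-i}\Psi_1\cdots\Psi_{i-1}\mathbf g_i,
\]
in which an empty product is the identity matrix. Let $\mathbf r_i$ denote the first row of $\Delta^{m-i}\Psi_1\cdots\Psi_{i-1}$. Then
\begin{equation}\label{3.3}
\Delta^m\langle A_1\cdots A_m\rangle=\sum_{i=1}^m\mathbf r_i\mathbf g_i.
\end{equation}

We now use Lemma \ref{lem2.3} a second time, in order to separate $\mathbf r_i$ from $\mathbf g_i$. We apply it to each of the $w$ products making up $\mathbf r_i\mathbf g_i$, taking $a$ to be the entry of $\mathbf r_i$ and $b$ the entry of $\mathbf g_i$. The coefficients $\phi$ form a column vector $\mathbf h_i$, and we write $\varepsilon_i$ for the sum of the terms $\psi b^p+\chi$. Thus
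\begin{equation}\label{3.4}
\Delta\mathbf r_i\mathbf g_i=\mathbf r_i^{[1]}\mathbf h_i+\varepsilon_i,
\end{equation}
where, by \eqref{3.2},
\begin{equation}\label{3.5}
L(\mathbf h_i)\le c\quad\text{and}\quad L(\varepsilon_i)\le w(2c^2w\lambda+c)\le 3c^2w^2\lambda.
\end{equation}

Finally, we define the block matrices
\[
B_i=\begin{pmatrix}\Psi_i^{[1]}&\mathbf h_i\\ 0&\Delta^p\end{pmatrix}\qquad(1\le i\le m).
\]
By \eqref{2.8}, \eqref{3.2} and \eqref{3.5}, these satisfy $L(B_i)\le c$. The upper right block of $B_1\cdots B_m$ is the column vector
\[
\sum_{i=1}^m\Delta^{p(m-i)}\Psi_1^{[1]}\cdots\Psi_{i-1}^{[1]}\mathbf h_i,
\]
whose first entry is $\sum_{i=1}^m\mathbf r_i^{[1]}\mathbf h_i$. We therefore conclude from \eqref{3.3} and \eqref{3.4} that
\[
\Delta^{m+1}\langle A_1\cdots A_m\rangle-\langle B_1\cdots B_m\rangle=\varepsilon_1+\ldots+\varepsilon_m,
\]
and the lemma follows from \eqref{3.5}.
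\end{proof}

By multiplying the factors together in pairs before applying this lemma, we may halve their number. The size of the matrices increases by only $1$ at each such step, and so the errors form a convergent series.

\begin{lemma}\label{lem3.3}
Let $h\ge 0$ and $w\ge 1$, and let $M_1,\ldots,M_{2^h}$ be $w\times w$ matrices over $\mathcal R$ with $L(M_i)\le c$. Then
\begin{equation}\label{3.6}
L\bigl(\Delta^{p^{h+1}}\langle M_1\cdots M_{2^h}\rangle\bigr)\le c^2+3c^7\sum_{j=1}^h2^{h-j}(w+j-1)^3.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $h$, for all $w$ simultaneously. The case $h=0$ is immediate from \eqref{2.8}. Suppose then that $h\ge 1$, and put
\[
m=2^{h-1}\quad\text{and}\quad e=p^{h+1}-p^h-m-1.
\]
Since $p^{h+1}-p^h\ge 2m\ge m+1$, we have $0\le e<p^{h+1}$. The number of non-zero digits of $e$ in base $p$ is therefore at most $h+1\le 2m$. We may consequently write $e=e_1+\ldots+e_m$, where each $e_i$ is a non-negative integer with at most two non-zero digits. By \eqref{2.8}, one has $L(\Delta^{e_i})\le c^2$, and so the matrices
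\[
A_i=\Delta^{e_i}M_{2i-1}M_{2i}\qquad(1\le i\le m)
\]
satisfy $L(A_i)\le wc^4$. Lemma \ref{lem3.2} now supplies $(w+1)\times(w+1)$ matrices $B_1,\ldots,B_m$, with $L(B_i)\le c$, for which
\[
\Delta^{e+m+1}\langle M_1\cdots M_{2^h}\rangle=\langle B_1\cdots B_m\rangle+\varepsilon,
\]
where $L(\varepsilon)\le 3c^6w^3m$. On multiplying by $\Delta^{p^h}$, we obtain
\[
\Delta^{p^{h+1}}\langle M_1\cdots M_{2^h}\rangle=\Delta^{p^h}\langle B_1\cdots B_m\rangle+\Delta^{p^h}\varepsilon.
\]
The inductive hypothesis, applied with $h-1$ and $w+1$, shows that the first term on the right has length at most
\[
c^2+3c^7\sum_{j=2}^h2^{h-j}(w+j-1)^3.
\]
By \eqref{2.8}, the second has length at most $3c^7w^32^{h-1}$. The sum of these two bounds is the right hand side of \eqref{3.6}, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.1}]
Choose $h$ with $n\le 2^h<2n$, and put $a_i=1$ for $n<i\le 2^h$. We apply Lemma \ref{lem3.3} with $w=1$, and take $P=p^{h+1}$. Since $\sum_{j\ge 1}j^32^{-j}=26$, we find that
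\[
L(\Delta^Pa_1\cdots a_n)\le c^2+78c^72^h\le 158c^7n.\qedhere
\]
\end{proof}

\section{Waring's problem in characteristic $p$}
All of our upper bounds descend from a single identity over the prime field. In this section, we write
\[
s_0=p^{283}\nu(k).
\]
Since $k\ge 2$, we have $\nu(k)\le 1+\log k/\log 2\le 3\log k$, and hence
\begin{equation}\label{4.1}
s_0\le 3p^{283}\log k.
\end{equation}

\begin{theorem}\label{thm4.1}
There exist a positive integer $N$, and polynomials $f_1,\ldots,f_{s_0}\in\mathbb F_p[t,y]$, such that
\begin{equation}\label{4.2}
(t^Q-t)^Ny=f_1(t,y)^k+\ldots+f_{s_0}(t,y)^k.
\end{equation}
\end{theorem}

\begin{proof}
Let $E=E_y$ and $F=F_y$ be the elements provided by Lemma \ref{lem2.2}. From \eqref{2.4} we have $\delta^Q=E^Q+y^QF^Q$, and therefore
\begin{equation}\label{4.3}
\delta^Qy=E^{Q-1}\cdot(yE)+y^k(yF)^{Q-1-k}\cdot(yF)^2\cdot F^{k-1}.
\end{equation}
Both $Q-1$ and $Q-1-k$ are non-negative multiples of $k$, so that $E^{Q-1}$ and $y^k(yF)^{Q-1-k}$ are $k$-th powers. In addition, the elements $yE$ and $yF$ have length at most $16$. Only the factor $F^{k-1}$ remains to be considered.

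Since $p\nmid k$, the integer $k-1$ has at most $\nu(k)$ non-zero digits in base $p$. Thus $F^{k-1}$ is a product of at most $\nu(k)$ factors $(F^u)^{p^j}$ with $1\le u<p$, and each of these has length at most $p^{16}\le c$. By Theorem \ref{thm3.1}, there is a power $P$ of $p$ with
\[
L(\Delta^PF^{k-1})\le 158c^7\nu(k).
\]
We multiply \eqref{4.3} by $\Delta^P$, and put $M=(p+2)P+Q$. In view of \eqref{2.8}, we obtain
\[
L(\delta^My)\le 16c+16^2\cdot 158c^7\nu(k)\le 2^{16}c^7\nu(k)\le p^{282}\nu(k).
\]
It follows that $\delta^My$ is a sum of $s_0$ $k$-th powers in $\mathbb F_p[t,y]$. Recall now that $(t^Q-t)^3=\delta\eta$ for some $\eta\in\mathbb F_p[t]$. On substituting $\eta^My$ for $y$, we arrive at \eqref{4.2} with $N=3M$.
\end{proof}

We fix an integer $N$ as in this theorem, and record the form in which the identity will be applied.

\begin{lemma}\label{lem4.2}
Let $R$ be an $\mathbb F_p$-algebra, let $\theta\in R$, and put $I=(\theta^Q-\theta)^NR$. Then every element of $I$ is a sum of $s_0$ $k$-th powers in $R$, and
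\[
v(R,k)\le v(R/I,k)+s_0.
\]
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{4.2} on substituting $\theta$ for $t$ and an arbitrary element of $R$ for $y$. If $a\in R$ is a sum of $k$-th powers, then so is its image in $R/I$. Hence $a$ differs from a sum of at most $v(R/I,k)$ $k$-th powers by an element of $I$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
As $\mathbb F$ is infinite, it contains an element $\theta$ with $\theta^Q\ne\theta$. When Lemma \ref{lem4.2} is applied with $R=\mathbb F[y]$, the ideal $I$ is the whole ring. Thus $y$ is a sum of $s_0$ $k$-th powers in $\mathbb F[y]$. Any element of an associative $\mathbb F$-algebra may be substituted for $y$ in this representation.
\end{proof}

Over a finite field the quotient $R/I$ need not vanish. We deal with it by means of two standard observations.

\begin{lemma}\label{lem4.3}
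If $\mathbb F$ is a finite field of characteristic $p$, then $v(\mathbb F,k)\le 9p\log k$.
\end{lemma}

\begin{proof}
Write $|\mathbb F|=p^n$. The sums of $k$-th powers form an $\mathbb F_p$-subspace of $\mathbb F$, and this subspace has a basis consisting of at most $n$ $k$-th powers. Hence $v(\mathbb F,k)\le (p-1)n$. If $p^n\le k^6$, then $n\le 9\log k$, and we are done.

Suppose instead that $p^n>k^6$. For each non-trivial additive character $\chi$ of $\mathbb F$, one has the Gauss sum estimate
\[
\biggl|\sum_{x\in\mathbb F}\chi(x^k)\biggr|\le (k-1)p^{n/2}
\]
(see \cite[Theorem 5.32]{LN1997}). By orthogonality, for each $a\in\mathbb F$ the equation $x_1^k+x_2^k+x_3^k=a$ has at least $p^{2n}-k^3p^{3n/2}>0$ solutions. In this case, therefore, we have $v(\mathbb F,k)\le 3$.
\end{proof}

\begin{lemma}\label{lem4.4}
Let $R$ be an Artinian $\mathbb F_p$-algebra, and suppose that $v(R/\mathfrak m,k)\le s$ for every maximal ideal $\mathfrak m$ of $R$. Then $v(R,k)\le s+p$.
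\end{lemma}

\begin{proof}
An Artinian ring is a finite product of local rings with nilpotent maximal ideals, and we may treat the factors separately. In such a local ring, every sum of $k$-th powers has the form $x_1^k+\ldots+x_s^k+\varepsilon$, with $\varepsilon$ nilpotent. The unit $1+\varepsilon$ has order a power of $p$, and is thus a $k$-th power, since $p\nmid k$. It remains only to note that $\varepsilon=(1+\varepsilon)+(p-1)\cdot 1^k$.
\end{proof}

We can now show that $v_q(k)$ agrees with its local counterpart
\[
g_q(k)=\max_{n\ge 1}v(\mathbb F_{q^n},k)
\]
up to an error that is linear in the number of non-zero digits of $k$.

\begin{theorem}\label{thm4.5}
One has $g_q(k)\le v_q(k)\le g_q(k)+p+s_0$.
\end{theorem}

\begin{proof}
Each field $\mathbb F_{q^n}$ is a quotient of $\mathbb F_q[t]$, and a sum of $k$-th powers in a quotient lifts to a sum of $k$-th powers. This gives the first inequality. For the second, we apply Lemma \ref{lem4.2} with $R=\mathbb F_q[t]$ and $\theta=t$. The ring $R/I$ is finite, and its residue fields are finite extensions of $\mathbb F_q$. Lemma \ref{lem4.4} therefore shows that $v(R/I,k)\le g_q(k)+p$.
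\end{proof}

On combining Theorem \ref{thm4.5} with Lemma \ref{lem4.3} and \eqref{4.1}, we see that
\[
v_q(k)\le (11p+3p^{283})\log k\le p^{300}\log k.
\]
In view of \eqref{2.1}, this establishes \eqref{1.1} for all $k\ge 2$, and with it the upper bound in \eqref{1.2}. We turn next to rings of higher dimension.

\begin{proof}[Proof of Theorem \ref{thm1.4}]
By \eqref{2.1} and \eqref{4.1}, it is enough to show that every Noetherian $\mathbb F_p$-algebra $R$ of dimension at most $d$ satisfies
\begin{equation}\label{4.4}
v(R,k)\le 9p\log k+p+(d+1)s_0.
\end{equation}
We use induction on $d$. When $d=0$, the ring $R$ is Artinian. If $\mathbb F$ is one of its residue fields, then $v(\mathbb F,k)\le 9p\log k$ when $\mathbb F$ is finite, by Lemma \ref{lem4.3}, and $v(\mathbb F,k)\le s_0$ when $\mathbb F$ is infinite, by Lemma \ref{lem4.2}. Thus \eqref{4.4} follows from Lemma \ref{lem4.4}.

Suppose now that $d\ge 1$. We may assume that $R$ has dimension exactly $d$. Let $\mathfrak p_1,\ldots,\mathfrak p_l$ be those minimal primes of $R$ that are not maximal. Each ring $R/\mathfrak p_i$ is a domain but not a field, and is consequently infinite. Choose $u_i\notin\mathfrak p_i$ lying in $\mathfrak p_j$ for every $j\ne i$. The image of $u_iR$ in $R/\mathfrak p_i$ is infinite, whereas $x^Q-x$ has at most $Q$ roots in this domain. There is therefore an element $\theta_i\in u_iR$ with $\theta_i^Q-\theta_i\notin\mathfrak p_i$.

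Put $\theta=\theta_1+\ldots+\theta_l$, so that $\theta\equiv\theta_i\pmod{\mathfrak p_i}$ for each $i$. The ideal $I=(\theta^Q-\theta)^NR$ is then contained in none of the primes $\mathfrak p_i$. Every chain of primes of length $d$ in $R$ begins at one of these, and so $R/I$ is either zero or of dimension at most $d-1$. The bound \eqref{4.4} now follows from the inductive hypothesis and Lemma \ref{lem4.2}.
\end{proof}

\section{An example related to Waring's problem in finite fields}
It remains to prove the lower bound in \eqref{1.2}. Finite fields in which the number of summands required is logarithmic in the exponent occur in the work of Winterhof and van de Woestijne \cite{WW2010}. The example below belongs to a family whose Waring numbers were computed by Podest\'a and Videla \cite{PV2019} by means of Hamming graphs. We include a short direct verification.

We use the following case of the irreducibility criterion for binomials \cite[Theorem 3.75]{LN1997}. Let $\mathbb F$ be a finite field, let $a$ generate $\mathbb F^\times$, and let $n\ge 2$. Suppose that every prime factor of $n$ divides $|\mathbb F|-1$, and that $|\mathbb F|\equiv 1\pmod 4$ if $4\mid n$. Then $x^n-a$ is irreducible over $\mathbb F$.

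\begin{lemma}\label{lem5.1}
Put $r=2$ when $q$ is odd, and $r=3$ when $q$ is even. Suppose that $n=r^j$, with $j\ge 1$. Then there is a positive integer $k<q^{2n}$ for which $v_q(k)\ge n$.
\end{lemma}

\begin{proof}
Let $a$ generate $\mathbb F_{q^2}^\times$. Since $4\mid q^2-1$ when $q$ is odd, and $3\mid q^2-1$ when $q$ is even, the polynomial $x^n-a$ is irreducible over $\mathbb F_{q^2}$. If $\zeta$ is one of its roots, then $1,\zeta,\ldots,\zeta^{n-1}$ form a basis for $\mathbb F_{q^{2n}}$ over $\mathbb F_{q^2}$.

Let $k$ be the index in $\mathbb F_{q^{2n}}^\times$ of the subgroup generated by $\zeta$. Then $k<q^{2n}$, and the non-zero $k$-th powers in $\mathbb F_{q^{2n}}$ are precisely the powers of $\zeta$. Because $\zeta^n=a$, each of these has just one non-zero coordinate with respect to our basis. The element $1+\zeta+\ldots+\zeta^{n-1}$ is therefore a sum of $n$, but of no fewer, $k$-th powers. Since $\mathbb F_{q^{2n}}$ is a quotient of $\mathbb F_q[t]$, we conclude that $v_q(k)\ge v(\mathbb F_{q^{2n}},k)\ge n$.
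\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm1.2}]
When $X<q^6$, the lower bound in \eqref{1.2} holds because $v_q(1)=1$. When $X\ge q^6$, let $n$ be the largest power of $r$ with $q^{2n}\le X$. Then $n\ge r$, and $X<q^{2rn}\le q^{6n}$. Lemma \ref{lem5.1} supplies an integer $k\le X$ with
\[
v_q(k)\ge n>\frac{\log X}{6\log q}.
\]
The upper bounds were established in \S4, and so the theorem is proved.
\end{proof}

\end{document}
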